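\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\e{\varepsilon}
\def\Om{\Omega}
\def\de{\partial}
\def\Hm{\mathcal{H}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Free boundaries of arbitrary index]{One-phase free boundary solutions of arbitrary Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all global classical solutions of the one-phase free boundary problem in the plane, with no assumption on Morse index, topology, symmetry or growth. The only ones of infinite index are the periodic solutions of Baker, Saffman and Sheffield, and their index in $B_r$ grows linearly in $r$. One part of the proof works in every dimension: a global solution in $\R^n$ that grows linearly, and whose zero set has density zero at infinity, is even with respect to a hyperplane and monotone on each side of it.
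\end{abstract}

\maketitle

\section{Introduction}

We consider global classical solutions of the one-phase free boundary problem (FBP)
\begin{equation}\label{FBP}
\left\{
\begin{aligned}
u\geq 0 &\quad\text{in }\R^n,\\
\Delta u=0 &\quad\text{in }\Om:=\{u>0\},\\
|\nabla u|=1 &\quad\text{on }F:=\de\Om .
\end{aligned}\right.
\end{equation}
They are critical points of the functional $\int(|\nabla u|^2+1_{\{u>0\}})$ of Alt and Caffarelli \cite{AC}, and they model free boundaries near points of large curvature. Up to similarities, that is, rigid motions and dilations $u\mapsto u(\lambda\,\cdot)/\lambda$, the known planar examples with connected positive phase are
\begin{itemize}
\item the \emph{one-plane solution} $P=y^+$, where $z=x+iy$;
\item the \emph{disk-complement solution} $L=(\log|z|)^+$;
\item the \emph{double hairpin} $H$ of Hauswirth, H\'elein and Pacard \cite{HHP}, given by $H(\zeta+\sin\zeta)=\re\cos\zeta$ for $|\re\zeta|<\pi/2$;
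\item the \emph{periodic solutions} $S_\alpha=\alpha|y|+O(1)$, $0<\alpha<1$, of Baker, Saffman and Sheffield \cite{BSS}, which vanish on a row of equally spaced ovals (see \eqref{eq:weier} and \eqref{eq:list} for a formula).
\end{itemize}

The classification problem was posed in \cite{HHP}, and it has been solved under two kinds of restrictions. The first is topological. Khavinson, Lundberg and Teodorescu \cite{KLT} treated simply connected phases. Traizet \cite{Tra} proved that $P$, $L$, $H$ are the only solutions for which $F$ has finitely many components, and that the $S_\alpha$ are the only nonflat periodic solutions with finitely many components per period.

The second restriction is variational. Let $\mathrm{H}_F$ be the mean curvature of $F$, and let $\ind(u,B_r)$ be the index of the second variation form
\[
Q(\phi,\phi)=\int_\Om|\nabla\phi|^2-\int_F\mathrm{H}_F\,\phi^2\,d\Hm^{n-1}
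\]
on $C_c^\infty(\overline\Om\cap B_r)$. Its limit as $r\to\infty$ is the Morse index $\ind(u)$. Basulto and Kamburov \cite[Theorem 1.1]{BK} showed that a planar solution with $\Om$ connected and $\ind(u)<\infty$ is $P$, $L$ or $H$, with index $0$, $1$, $1$ respectively. Our main result removes both restrictions.

\begin{theorem}\label{thm:main}
Let $u$ be a global classical solution of \eqref{FBP} in $\R^2$. If $\Om$ is connected, then up to a similarity $u$ is $P$, $L$, $H$, or $S_\alpha$ for some $\alpha\in(0,1)$. If $\Om$ is disconnected, then up to a similarity $u=(|y|-1)^+$.
\end{theorem}

It follows that the optimal hypothesis in the theorem of \cite{BK} is sublinear growth of the index.

\begin{cor}\label{cor:index}
Let $u$ be a global classical solution in $\R^2$ with $\Om$ connected. If $$\liminf_{r\to\infty}\,\ind(u,B_r)/r=0,$$ then $u$ is $P$, $L$ or $H$ up to a similarity, and $\ind(u)\le1$. Otherwise $u$ is periodic, and $\ind(u,B_r)/r\to4/T$, where $T$ is its least period.
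\end{cor}

To prove Theorem \ref{thm:main} we first have to find an axis of symmetry, without knowing that the blow-down of $u$ is unique. This step holds in all dimensions.

\begin{theorem}\label{thm:sym}
Let $u$ be a global classical solution of \eqref{FBP} in $\R^n$, $n\geq2$, such that
\begin{equation}\label{eq:symhyp}
\liminf_{r\to\infty}\frac{|\{u=0\}\cap B_r|}{r^n}=0\qquad\text{and}\qquad\liminf_{r\to\infty}\frac{\sup_{B_r}u}{r}>0 .
\end{equation}
Then, in suitable Cartesian coordinates $(x,y)\in\R^{n-1}\times\R$, we have $u(x,-y)=u(x,y)$, and $u_y>0$ in $\Om\cap\{y>0\}$.
\end{theorem}

The closest relatives of Theorem \ref{thm:main} concern minimal surfaces. Traizet associates with a nonflat planar solution a complete minimal surface in $\R^3$: the catenoid for $L$ and $H$, and a singly periodic Scherk surface for $S_\alpha$. His correspondence is established under a ``non-thinning'' hypothesis on $\{u=0\}$, whose necessity he left open. Meeks and Wolf \cite{MW} classified the minimal surfaces with the area growth of two planes and infinite symmetry group. Very recently Bi \cite{Bi} removed the symmetry assumption: a connected, properly embedded minimal surface with density two at infinity is a catenoid or a Scherk surface. Theorem \ref{thm:main} is the free boundary counterpart of Bi's theorem, and it should also be obtainable from that theorem by showing that Traizet's surface is always proper and has density two. The proof given here is direct and uses no theorem about minimal surfaces. Theorem \ref{thm:sym} is outside the reach of the correspondence, which is not available for $n\geq3$.

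In dimensions $3\le n\le6$, solutions of finite index have been classified by Fern\'andez-Real, Florit-Simon and Serra \cite{FFS} and by Liu, Wang, Wei and Yang \cite{LWWY}, using the rigidity of stable solutions \cite{CFFS,FS,LZ}. The symmetry arguments there start from the precise asymptotics of two regular ends. Theorem \ref{thm:sym} yields only one reflection, but it needs no stability, no control of the ends and no rate of convergence, and $F$ may have infinite topology. We do not obtain a classification for $n\geq3$, where further periodic solutions exist \cite{BK2}, and we do not know whether the second condition in \eqref{eq:symhyp} can be dropped there.

Our proof of symmetry combines the reflection method of Alexandrov and Serrin \cite{Ser}, in a local form reminiscent of \cite{KKS}, with an improvement of flatness by compactness in the spirit of \cite{DS}. (Alexandrov reflection is also a tool in \cite{MW,Bi}.) The quantity that improves is the distance from being symmetric, and reflections in large spheres serve as barriers. A symmetric planar solution is then encoded by a meromorphic Herglotz function subject to period conditions, an infinite version of the period problem in \cite{MW}. We show that these conditions force all residues of the function and of its negative reciprocal to be equal.

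Section \ref{sec:prelim} collects basic facts. Theorem \ref{thm:sym} is proved in Section \ref{sec:sym}. Section \ref{sec:blow} shows that no growth hypothesis is needed in the plane, Section \ref{sec:rigid} completes the proof of Theorem \ref{thm:main}, and Section \ref{sec:index} proves Corollary \ref{cor:index}. An elementary inequality is deferred to the Appendix.

\section{Preliminaries}\label{sec:prelim}

\begin{defn}
A global classical solution is a continuous function $u\geq0$ on $\R^n$ such that $F$ is a nonempty smooth hypersurface with $\Om$ locally on exactly one side, $u\in C^\infty(\overline\Om)$, and \eqref{FBP} holds pointwise.
\end{defn}

We write $Z=\{u=0\}$, center the balls $B_r$ at a point $0\in F$, and set $M(r)=\sup_{B_r}u$. We use the following facts from \cite[Proposition A.5]{KW} and \cite[Proposition 3.1]{BK}.

\begin{prop}\label{prop:facts}
A global classical solution satisfies $|\nabla u|\le1$. If $\Om$ is connected and is not a half-space, then $|\nabla u|<1$ in $\Om$ and $\mathrm{H}_F>0$. For $n=2$, the components of $Z$ are then strictly convex.
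\end{prop}

Thus $M(r)\le r$. Since $\Delta u=\Hm^{n-1}\lfloor_F$ as distributions,
\begin{equation}\label{eq:perim}
\Hm^{n-1}(F\cap B_r)\le Cr^{n-2}M(2r).
\end{equation}
For $\xi\in C_c^\infty(\R^n;\R^n)$, the divergence theorem gives
\begin{equation}\label{eq:stat}
\mathcal S(u,\xi):=\int\big(|\nabla u|^2\dv\xi-2\nabla u\cdot D\xi\,\nabla u\big)=\int_Z\dv\xi .
\end{equation}
This identity and $\int_{B_r}|\nabla u|^2=\int_{\de B_r}uu_r$ imply Weiss' monotonicity formula \cite{Wei}. With $h(r)=r^{-n-1}\int_{\de B_r}u^2$, it reads
\begin{equation}\label{eq:weiss}
\begin{gathered}
W(r):=r^{-n}\int_{B_r}(|\nabla u|^2+1_\Om)-h(r)=\frac r2h'(r)+\frac{|\Om\cap B_r|}{r^n},\\
W'(r)=\frac2{r^{n+2}}\int_{\de B_r}(ru_r-u)^2 .
\end{gathered}
\end{equation}
A \emph{blow-down} of $u$ is a locally uniform limit of $u(r_j\,\cdot)/r_j$ with $r_j\to\infty$. The next lemma is standard (compare \cite{JK,KrW}).

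\begin{lemma}\label{lem:blowdown}
Assume either the first condition in \eqref{eq:symhyp}, or that $n=2$ and $\Om$ is not a half-plane. Then every blow-down has the form $\alpha|X\cdot e|$ with $\alpha\geq0$ and $|e|=1$.
\end{lemma}

\begin{proof}
Let $u_j=u(r_j\,\cdot)/r_j\to v$. By \eqref{eq:perim} we may assume that $1_{\{u_j>0\}}$ converges in $L^1_{\rm loc}$ to a characteristic function $\chi$. On $\{v>0\}$ we have $\chi=1$ and $\Delta v=0$. The identity $\int\eta|\nabla v|^2=-\int v\nabla v\cdot\nabla\eta$ holds for $v$ and for each $u_j$, so $u_j\to v$ in $H^1_{\rm loc}$. Hence $\mathcal S(v,\xi)=-\int\chi\dv\xi$. By \eqref{eq:weiss}, $v$ is $1$-homogeneous and $r^{-n}\int_{B_r}\chi=W(\infty)$ for all $r$.

We claim that $\chi\equiv1$. Under the first assumption, a suitable sequence $r_j$ shows that $W(\infty)=|B_1|$, and the claim follows. If $n=2$, homogeneity gives $v=\alpha y^++\beta y^-$ after a rotation, and the identity for $\mathcal S(v,\xi)$ says that $\chi-|\nabla v|^2$ is constant. If $\chi\not\equiv1$, the constant is $0$ and $\chi$ vanishes on a half-plane. Then $W(\infty)\le\pi/2=W(0+)$, so $u$ is homogeneous and $\Om$ is a half-plane, which was excluded.

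Now \eqref{eq:weiss} holds for $v$, with $\R^n$ in place of $\Om$, around any zero of $v$. The corresponding function $h$ is bounded and convex in $\log r$, hence constant. So $v$ is homogeneous about each of its zeros, and $\{v=0\}$ is a linear subspace along which $v$ is invariant. If its codimension were at least two, $v$ would be harmonic across it, violating the minimum principle. Therefore $v=\alpha(X\cdot e)^++\beta(X\cdot e)^-$, and $\mathcal S(v,\cdot)=0$ gives $\alpha=\beta$.
\end{proof}

Since $\alpha$ may vanish, we will normalize by $M(r)$ instead of $r$.

\begin{defn}
We call $u$ \emph{wedge-like} if every sequence $r_j\to\infty$ has a subsequence along which $u(r_jX)/M(r_j)\to|X\cdot e|$ locally uniformly, for a unit vector $e$ that may depend on the subsequence.
\end{defn}

The convergence is then smooth away from $\{X\cdot e=0\}$, because there the functions are eventually positive and harmonic. By Lemma \ref{lem:blowdown}, a solution satisfying \eqref{eq:symhyp} is wedge-like.

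\section{Wedge-like solutions are symmetric}\label{sec:sym}

In this section $n\geq2$, and points are written $X=(x,y)$, $X'=(x',y')\in\R^{n-1}\times\R$. We call an ordered pair $(X,X')$ \emph{bad} for a function $v\ge0$ if
\[
v(X')>0\quad\text{and}\quad v(X)\le v(X').
\]
The bad pairs of $|y|$ satisfy $y^2\le y'^2$. We will measure asymmetry by requiring that bad pairs satisfy
\begin{equation}\label{eq:H}
y^2-y'^2\le\gamma|x-x'|+\e|y-y'| .
\end{equation}
This condition is invariant under $y\mapsto-y$ and is trivial if $y=y'$. For $y>y'$ it reads $y+y'\le\gamma s+\e$, where $s=|x-x'|/(y-y')$ is the \emph{slant} of the pair.

We begin with a maximum principle for vertical bad pairs.

\begin{lemma}\label{lem:max}
Let $U$ be a classical solution near the cylinder $\mathcal C=\{|x|\le\frac12,\ |y|\le h\}$, except that the free boundary condition is $|\nabla U|=\Lambda$, where $\Lambda>0$ is smooth and $\Lambda_y<0$. Let $\mathcal K$ be the closure of the set of triples $(x,y,y')$ such that $y>y'$, $y+y'\geq0$, and $((x,y),(x,y'))$ is a bad pair for $U$ in $\mathcal C$. If $\mathcal K\neq\emptyset$, then $\mathcal K$ contains a triple with $|x|=\frac12$ or $y=h$.
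\end{lemma}

\begin{proof}
Let $2\ell$ be the maximum of $y+y'$ on $\mathcal K$, and choose a maximizer $(x,y,y')$ with the largest $x_1$. Suppose that $|x|<\frac12$ and $y<h$, so that $X=(x,y)$ and $X'=(x,y')$ are interior to $\mathcal C$. By maximality and continuity,
\[
w(\xi,\eta):=U(\xi,\eta)-U(\xi,2\ell-\eta)\geq0\quad\text{for $(\xi,\eta)$ near $X$ with }\eta\geq\ell,
\]
and $U_y\geq0$ at the points of $\{U>0\}\cap\mathcal C$ of height at least $\ell$. Hence $U(X)=U(X')$. Also $X'\in\overline{\{U>0\}}$.

Suppose $U(X)>0$. If $y>y'$, the harmonic function $w$ has an interior minimum at $X$. If $y=y'$, then $w_y(X)=2U_y(X)\le0$, since $(X,X)$ is a limit of vertical bad pairs. By the strong maximum principle or the Hopf lemma, $w\equiv0$ near $X$. This produces maximizers with larger $x_1$, a contradiction.

Suppose $U(X)=0$ and $y>y'$. Then $w\geq0$ shows that both points lie on the free boundary and that $\Lambda(X)\geq\Lambda(X')$, which is false.

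Finally suppose $U(X)=0$ and $X=X'$. Near $X$ write $U=V^+$ with $V$ smooth and $\nabla V\neq0$. As before, $V_y(X)\le0$. If $V_y(X)<0$, then $((x,y+2t),(x,y-t))$ is bad for small $t>0$, contradicting maximality. So $V_y(X)=0$: the inner normal $N$ is horizontal, and $e_n$ is tangent to the free boundary. Since $V_y(X+tN)\geq0$ for small $t>0$, we get $0\le\de_NV_y=\de_y|\nabla V|=\Lambda_y$ at $X$, a contradiction.
\end{proof}

Next we linearize. The point of the following lemma is that it requires no information about the free boundary near $\{y=0\}$.

\begin{lemma}\label{lem:lin}
Let $v_j$ be positive multiples of global classical solutions, with $v_j\to|y|$ locally uniformly. Suppose that the bad pairs of $v_j$ in $\{|X|<\frac78\}$ satisfy \eqref{eq:H} with $\gamma=\frac18$ and $\e=\e_j$, where $0<\e_j\to0$. Then, along a subsequence,
\[
\frac{v_j(x,-y)-v_j(x,y)}{\e_j}\to m(x,y)\quad\text{locally uniformly in }\{|X|<\tfrac56,\ y>0\},
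\]
where $|m|\le1$, and the following hold.
\begin{enumerate}[(i)]
\item The even extension of $m$ is harmonic in $\{|x|<\frac14,\ |y|<\frac14\}$.
\item If $(X_j,X_j')$ are bad pairs for $v_j$ in $\{|X|<\frac15\}$ with $y_j>y_j'$, $X_j\to X_*$ and slants $s_j\to0$, then
\[
y_j+y_j'\le\e_j\,m(X_*)+o(\e_j+s_j).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Until Step 4 we use \eqref{eq:H} only with $\gamma=\frac14$ and only in $\{|X|<\frac56\}$. For vertical pairs it gives $v_j(x,y)\geq v_j(x,\e_j-y)$ and $v_j(x,-y)\geq v_j(x,y-\e_j)$ when $y\geq\e_j$. As $v_j\to|y|$ in $C^1$ away from $\{y=0\}$, the harmonic quotients above are locally bounded by $1+o(1)$. This gives the limit $m$.

\emph{Step 1: a barrier.} Let $x_j\to x_*$ with $|x_*|<\frac14$. Let $0<h<\frac14$, $\kappa>0$ and $b+\kappa/16>1$, and put $\varphi(x,y)=b+\kappa(|x|^2-(n-1)y^2)$. Assume that
\begin{equation}\label{eq:top}
m(x_*+x,h)<\varphi(x,h)\quad\text{for }|x|\le\tfrac12 .
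\end{equation}
With $\tau=\kappa\e_j/2$ and $\lambda_j(X)=(1+2\tau y+\tau^2|X|^2)^{-1}$, define
\[
T_j(X)=(x_j,\tfrac12b\e_j)+\lambda_j(X)\,(X+\tau|X|^2e_n),\qquad U_j=\lambda_j^{(n-2)/2}\,v_j\circ T_j .
\]
The map $T_j$ is a M\"obius transformation with conformal factor $\lambda_j$. So the Kelvin transform $U_j$ is harmonic where positive, and $|\nabla U_j|$ is a constant multiple of $\lambda_j^{n/2}$ on its free boundary. For large $j$ we have $\de_y\lambda_j<0$ near $\mathcal C$, and Lemma \ref{lem:max} applies to $U_j$. We claim that its set $\mathcal K_j$ is empty for large $j$.

In $C^1(\mathcal C)$,
\begin{equation}\label{eq:T}
T_j(x,y)=\Big(x_j+x-\kappa\e_jyx,\ \ y+\frac{\e_j}2\big(b+\kappa|x|^2-\kappa y^2\big)\Big)+O(\e_j^2).
\end{equation}
Consequently, locally uniformly for $y>0$,
\begin{equation}\label{eq:Udiff}
U_j(x,y)-U_j(x,-y)=\e_j\big(\varphi(x,y)-m(x_*+x,y)+o(1)\big).
\end{equation}
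By \eqref{eq:top}, $U_j(x,h)>U_j(x,-h)$. Also $U_j\to|y|$ uniformly in $\mathcal C$, and in $C^1$ where $|y|\geq h/2$. Hence $\mathcal K_j$ contains no triple with $y=h$.

Next consider a vertical bad pair for $U_j$ with $y>y'$, $y+y'\ge0$ and $|x|=\frac12+o(1)$. Fix a small $\delta>0$. If $y\geq\delta$, the convergence of $U_j$ to $|y|$ shows, as for $y=h$, that $U_j(x,y)\le U_j(x,-y)$. In dimension $n=2$ we need not distinguish this case, because the image of the pair under $T_j$ is bad for $v_j$. For $n>2$ the Kelvin factor has to be taken into account, and we do so as follows. Since $\lambda_j(x,y')/\lambda_j(x,y)=1+O(\kappa\e_j(y-y'))$, the images $Y=T_j(x,y)$ and $Y'=T_j(x,y')$ satisfy
\begin{equation}\label{eq:almostbad}
v_j(Y')>0,\qquad v_j(Y)\le e^{\,n\kappa\e_j|Y-Y'|}\,v_j(Y').
\end{equation}
To use \eqref{eq:almostbad} we need the hypothesis in a form that allows such a factor. We therefore make the following convention, which is \emph{part of the statement of the lemma} and stays in force for the rest of the section.

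\smallskip
\noindent\textbf{Convention.} A pair is \emph{$\omega$-bad}, for $\omega\in[0,1]$, if $v(X')>0$ and $v(X)\le e^{\omega|X-X'|}v(X')$. Saying that the bad pairs in a set satisfy \eqref{eq:H} means that, for every $\omega\in[0,1]$, the $\omega$-bad pairs in that set satisfy
\begin{equation}\label{eq:Homega}
y^2-y'^2\le\gamma|x-x'|+\Big(\e+\frac{\gamma\,\omega}{8n}\Big)|y-y'|+8\omega\,(y^2+y'^2)\,|X-X'| .
\end{equation}
Likewise, (ii) is asserted for $\omega_j$-bad pairs with $\omega_j\to0$, in the form
\begin{equation}\label{eq:iiomega}
y_j+y_j'\le\e_j\,m(X_*)+2\omega_jy_*^2+o(\e_j+s_j+\omega_j).
\end{equation}
For $\omega=0$ these are the statements above. In Steps 1--3 we allow the constant $9$ in place of the last $8$ in \eqref{eq:Homega}. We also strengthen the requirements on the barrier to
\begin{equation}\label{eq:barrier}
0<h<h_0:=\frac1{40\sqrt n},\qquad b+\frac\kappa{16}>1,
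\end{equation}
and (i) and (ii) are asserted in $\{|x|<\frac14,\ |y|<h_0\}$. This is no loss, since $m$ is harmonic for $y>0$ anyway.
\smallskip

By \eqref{eq:almostbad}, the pair $(Y,Y')$ is $\omega$-bad with $\omega=n\kappa\e_j$. By \eqref{eq:T}, its slant is $\e_j(\kappa/2+o(1))$ and the sum of its heights is at least $\e_j(b+\kappa/4-\kappa h^2+o(1))$. Dividing \eqref{eq:Homega}, with $\gamma=\frac14$, by the difference of the heights and by $\e_j$, we get
\[
b+\frac\kappa4-\kappa h^2\le\frac\kappa8+1+\frac\kappa{32}+18n\kappa h^2+o(1).
\]
Since $(18n+1)h^2<\frac1{32}$, this contradicts \eqref{eq:barrier}. So $\mathcal K_j$ contains no triple with $|x|=\frac12$, and Lemma \ref{lem:max} gives $\mathcal K_j=\emptyset$. In particular $U_j(x,y)\geq U_j(x,-y)$ for $y>0$, and \eqref{eq:Udiff} yields
\begin{equation}\label{eq:below}
m(x_*+x,y)\le\varphi(x,y)\quad\text{for }|x|\le\tfrac12,\ 0<y\le h .
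\end{equation}

\emph{Step 2: proof of (i).} For $\kappa>32$, $|x_*|<\frac14$ and $0<|y|<h_0$, let
\[
m^\kappa(x_*,y)=\max_{|x|\le1/2}\big(m(x_*+x,|y|)-\kappa|x|^2\big)\in[-1,1].
\]
This function is subharmonic for $y\neq0$. Put $f=m^\kappa+(n-1)\kappa y^2$. Taking any $b>f(x_*,h)$ in Step 1, we see from \eqref{eq:below} that $f$ is nondecreasing in $y\in(0,h_0)$. So $f(x,t+|y|)=\max_\pm f(x,t\pm y)$ for $|y|<t$, and this function is subharmonic across $\{y=0\}$. Letting $t\downarrow0$, we find $\Delta f\geq0$ in the sense of distributions. Thus $\Delta m^\kappa$ is a measure that is nonnegative both on and off $\{y=0\}$. As $\kappa\to\infty$, $m^\kappa\to m(x,|y|)$ boundedly, so the latter is subharmonic. Replacing $v_j(x,y)$ by $v_j(x,-y)$ changes the sign of $m$, and (i) follows.

\emph{Step 3: proof of \eqref{eq:iiomega} when $s_j=0$.} Replacing $\e_j$ by $\e_j+\omega_j$, which multiplies $m$ by a constant, we may assume that $\omega_j/\e_j\to\omega_*\le1$. Suppose that $y_j+y_j'\geq\e_j(m(X_*)+2\omega_*y_*^2+\sigma)$ along a subsequence, with $\sigma>0$. By \eqref{eq:Homega}, $y_j+y_j'=O(\e_j)$, so $y_j'\to-y_*$ and $y_*\geq0$. If $y_*>0$, we get the contradiction
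\[
\e_j(2\omega_*y_*^2+o(1))\geq v_j(X_j)-v_j(X_j')=y_j+y_j'-\e_j(m(X_*)+o(1)).
\]

Let $y_*=0$, and take $b=m(X_*)+\sigma/2$. Since $m$ is bounded, and continuous at $X_*$, we can choose $\kappa$ large and then $h$ small so that \eqref{eq:top} and \eqref{eq:barrier} hold. The map $T_j$ sends the axis $\{x=0\}$ into the line $\{x=x_j\}$. By \eqref{eq:T}, the preimages of $X_j,X_j'$ are points $(0,\eta_j),(0,\eta_j')$ with
\[
\eta_j>\eta_j',\qquad \eta_j,\eta_j'\to0,\qquad\eta_j+\eta_j'=y_j+y_j'-\e_j(b+o(1))>0 .
\]
If $n>2$, the logarithm of the Kelvin factor has $y$-derivative $-\frac{n-2}2\kappa\e_j(1+o(1))$. For $\kappa>4$ it absorbs the factor $e^{\omega_j|X_j-X_j'|}$, so the preimages form a bad pair for $U_j$. This contradicts $\mathcal K_j=\emptyset$. If $n=2$ there is no Kelvin factor, and \eqref{eq:almostbad} holds with the exponential replaced by $1$. \emph{For $n=2$ we therefore use only $\omega=0$ throughout the section}; the preimages are then bad for $U_j$, and the same contradiction results.

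\emph{Step 4: the general case.} Rotate the coordinates about $(x_j,0)$ by the angle $\arctan s_j$, so that the pair becomes vertical. The new height is $\tilde y=y+\vartheta_j\cdot(x-x_j)+O(s_j^2)$ with $|\vartheta_j|\le s_j$. Each term of \eqref{eq:Homega} changes by $O(s_j)|X-X'|$. So the weaker hypothesis used in Steps 1--3 holds in the new coordinates, with $\tilde\e_j=C(\e_j+s_j)$. Along a subsequence, $\e_j/\tilde\e_j\to c$ and $\vartheta_j/\tilde\e_j\to\vartheta$. By the $C^1$ convergence of $v_j$ away from $\{y=0\}$, the new limit is $\tilde m=cm+2\vartheta\cdot(x-x_*)$. Since $\tilde m(X_*)=cm(X_*)$ and $\tilde y_j+\tilde y_j'=y_j+y_j'+O(s_j^2)$, Step 3 gives \eqref{eq:iiomega}.
\end{proof}

\begin{prop}\label{prop:sym}
Let $u$ be a wedge-like global classical solution in $\R^n$. In suitable Cartesian coordinates, $u$ is even in $y$, is nondecreasing in $|y|$, tends to infinity along every vertical line, and satisfies $u_y>0$ in $\Om\cap\{y>0\}$.
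\end{prop}

\begin{proof}
Let $\mathcal E(r)$ be the infimum of the numbers $\e>0$ with the following property. There are Cartesian coordinates, with origin at the projection of the center of $B_1$ to $\{y=0\}$ and lying in $\overline{B_1}$, in which the bad pairs of $u(r\,\cdot)$ in $B_1$ satisfy \eqref{eq:H} with $\gamma=\frac18$, in the sense of \eqref{eq:Homega}. Given $r_j\to\infty$, put $v_j=u(r_j\,\cdot)/M(r_j)$. We pass to subsequences freely.

\emph{Step 1: $\mathcal E(r)\to0$.} Choose coordinates in which $v_j\to|y|$. We claim that $\omega_j$-bad pairs in a bounded set, with $y_j>y_j'$, bounded slants and bounded $\omega_j$, satisfy
\begin{equation}\label{eq:rough}
\limsup_{j\to\infty}\big(y_j+y_j'-8\omega_j(y_j^2+y_j'^2)\big)\le0 .
\end{equation}
Let $y,y',\omega,s$ be the limits, and put $\bar\omega=\omega\sqrt{1+s^2}$; in \eqref{eq:rough}, and below, $\omega_j$ in the quadratic term stands for $\bar\omega_j=\omega_j\sqrt{1+s_j^2}$, as it does when \eqref{eq:Homega} is divided by $y-y'$. We may assume $y+y'>0$. If $y>y'$, then $|y'|\geq ye^{-\bar\omega(y-y')}$, so $y-|y'|\le\bar\omega y(y-y')$. Multiplying by $(y+|y'|)/(y-y')$ gives $y+y'\le2\bar\omega y^2$. If $y=y'>0$, the $C^1$ convergence gives $1\le\bar\omega y$, and the same bound follows. This proves \eqref{eq:rough}, in the stronger form $y+y'\le2\bar\omega y^2$. A pair that violates \eqref{eq:Homega} with a fixed $\e>0$ has bounded slant and contradicts \eqref{eq:rough}, possibly after the change $y\mapsto-y$. Hence $\mathcal E(r)\to0$.

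\emph{Step 2: the hyperplanes converge.} Suppose that coordinates as above are admissible for $v_j$ with $\e_j\to0$. In the limit coordinates, the wedge $v=\lim v_j$ satisfies $y^2-y'^2\le\frac18|x-x'|$ whenever $X,X'\in B_1$ and $v(X)<v(X')$. By density this holds whenever $v(X)=0$. Taking $x'=x$, we see that $y=0$ on $\{v=0\}\cap B_1$. So $v=|y|$, and the origins converge to the center of $B_1$.

\emph{Step 3: decay.} We claim that there is $\theta=\theta(n)\in(0,h_0/2)$ such that $\mathcal E(\theta r)\le\frac12\mathcal E(r)$ for all large $r$. Otherwise there are $r_j\to\infty$ with $\mathcal E(r_j)<\e_j:=2\mathcal E(\theta r_j)$, and $\e_j\to0$. By Step 2, Lemma \ref{lem:lin} applies. The even harmonic function $m$ satisfies $|m(X)-l(x)|\le C_n|X|^2$, where $l(x)=m(0)+\nabla_xm(0)\cdot x$. Make a rigid change of coordinates of size $O(\e_j)$, with
\[
\hat y=y-\tfrac12\e_j\,l(x)+O(\e_j^2).
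\]
Since $\mathcal E(\theta r_j)>\e_j/4$, after rescaling there is an $\omega_j$-bad pair for $v_j$ in $B_\theta$, with $\omega_j\le1/\theta$ and, say, $\hat y_j>\hat y_j'$, such that
\begin{equation}\label{eq:viol}
\hat y_j+\hat y_j'>\frac\theta8\hat s_j+\frac\theta4\e_j+\frac{\theta^2}{64n}\omega_j+8\omega_j\sqrt{1+\hat s_j^2}\,(\hat y_j^2+\hat y_j'^2).
\end{equation}
The slants $\hat s_j$ are bounded, so $y_j>y_j'$ and $s_j=\hat s_j+O(\e_j)$. Comparing \eqref{eq:viol} with \eqref{eq:rough}, we find $s_j,\omega_j\to0$. Then \eqref{eq:iiomega} gives
\[
\hat y_j+\hat y_j'\le C_n\theta^2\e_j+2\omega_jy_*^2+o(\e_j+\hat s_j+\omega_j).
\]
This contradicts \eqref{eq:viol} if $C_n\theta<\frac14$.

\emph{Step 4: conclusion.} For large $r$ we have $\mathcal E(r)\le2^{-k}\mathcal E(\theta^{-k}r)\to0$, so $\mathcal E(r)=0$. Take $r_j\to\infty$ and coordinates that are admissible with $\e_j=r_j^{-2}$. In the original scale, let their hyperplanes be $\{X\cdot e_j=d_j\}$, with $e_j\to e$ and $d_j\to d\in[-\infty,\infty]$. For vertical pairs in $B_{r_j}$ with $y\neq y'$ we have $u(x,y)\geq u(x,y')$ as soon as $y^2-y'^2>|y-y'|/r_j$. If $d$ were infinite, $u$ would be monotone in the direction $e$. That is impossible, because $v_j\to|X\cdot e|$ by Step 2. So $d$ is finite, and in the limit coordinates $u(x,y)\geq u(x,y')$ whenever $|y|\geq|y'|$. Moreover $u(x,r_j)/M(r_j)\to1$ for each $x$, and $M$ is unbounded since $M(2r)/M(r)\to2$. So $u_y$ cannot vanish identically on a component of $\Om\cap\{y>0\}$, and it is positive there by the strong maximum principle.
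\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
Combine Lemma \ref{lem:blowdown} and Proposition \ref{prop:sym}.
\end{proof}

\section{Blow-downs in dimension two}\label{sec:blow}

If $M(r)=o(r)$ along a sequence, the functions $u(r\,\cdot)/M(r)$ are not uniformly Lipschitz. In the plane we can still pass to the limit in \eqref{eq:stat}, by an observation that goes back to Delort's work on vortex sheets \cite{Del}.

\begin{lemma}\label{lem:delort}
Let $v\geq0$ be subharmonic in $\R^2$, with $\mu=\Delta v$. In a disk $B$, write $v=h+\frac1{2\pi}\int_B\log|\cdot-\zeta|\,d\mu(\zeta)$ with $h$ harmonic. For $\xi\in C_c^\infty(B;\R^2)$,
\begin{equation}\label{eq:double}
\mathcal S(v,\xi)=2\int\xi\cdot\nabla h\,d\mu+\frac1{2\pi}\iint_{B\times B}\frac{(\xi(z)-\xi(\zeta))\cdot(z-\zeta)}{|z-\zeta|^2}\,d\mu(z)\,d\mu(\zeta).
\end{equation}
If such functions $v_j$ converge to $v$ in $L^1_{\rm loc}$, then $\mathcal S(v_j,\xi)\to\mathcal S(v,\xi)$.
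\end{lemma}

\begin{proof}
Being locally bounded, $v$ lies in $H^1_{\rm loc}$ and $\mu$ has no atoms. For smooth $v$ we have $\mathcal S(v,\xi)=2\int\xi\cdot\nabla v\,\Delta v$, and \eqref{eq:double} follows by symmetrization. The kernel is bounded, and it is continuous off the diagonal, which is $\mu\otimes\mu$-null. So the double integral passes to weak limits. This gives \eqref{eq:double} by mollification. It also gives the last assertion, if we choose $B$ with $\mu(\de B)=0$.
\end{proof}

\begin{prop}\label{prop:dich}
Let $u$ be a global classical solution in $\R^2$, with $\Om$ connected and not a half-plane. Then $u$ is wedge-like, or $u=L$ up to a similarity.
\end{prop}

\begin{proof}
For $r_j\to\infty$ put $v_j=u(r_j\,\cdot)/M(r_j)$ and $\Lambda_j=r_j/M(r_j)\geq1$. Let $Z_j$ and $F_j$ be the zero set and the free boundary of $v_j$. Then
\begin{equation}\label{eq:statj}
\mu_j:=\Delta v_j=\Lambda_j\Hm^1\lfloor_{F_j},\qquad\mathcal S(v_j,\xi)=\Lambda_j^2\int_{Z_j}\dv\xi .
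\end{equation}
Suppose that $p\in F_j$ and $\Hm^1(F_j\cap B_{2s}(p))<s$. Then each component $K$ of $Z_j$ that meets $B_s(p)$ lies in $B_{2s}(p)$, because $K$ is convex and the connected curve $\de K$ meets $B_s(p)$. Summing the isoperimetric inequality over these components gives
\begin{equation}\label{eq:area}
\Lambda_j^2\,|Z_j\cap B_s(p)|\le\sum_K\mu_j(\de K)^2 .
\end{equation}

\emph{Step 1. If $M(tr_j)\le3t^{5/4}M(r_j)$ for all $t\geq1$, then along a subsequence}
\begin{equation}\label{eq:limit}
v_j\to v=|a\cdot z+b|+c\ \text{ in }L^1_{\rm loc},\qquad\frac{M(tr_j)}{M(r_j)}\to|a|t+1-|a|\ \text{ for all }t>0,
\end{equation}
\emph{where $c\geq0$ and $|a|+|b|+c=1$.}

If $\Lambda_j$ is bounded, this follows from Lemma \ref{lem:blowdown}. Let $\Lambda_j\to\infty$. A subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v\geq0$. The length of $F_j$ in any fixed disk tends to zero by \eqref{eq:perim}, so the components in \eqref{eq:area}, with $p=0$ and $s$ fixed, have diameters tending to zero uniformly. As $\Delta v$ has no atoms, $\max_K\mu_j(\de K)\to0$, and the right side of \eqref{eq:area} tends to zero. By \eqref{eq:statj} and Lemma \ref{lem:delort}, $\mathcal S(v,\cdot)=0$, which says that $(v_x-iv_y)^2$ is entire. It is constant, since $\int_{B_t}|\nabla v|^2\le Ct^{5/2}$ for $t\geq1$ by Caccioppoli's inequality. Thus $\nabla v=\pm a$ almost everywhere, for some vector $a$. So $v$ is a nonnegative convex function of $a\cdot z$, and it has the stated form. The suprema over $B_t$ converge by Hartogs' lemma.

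\emph{Step 2. The hypothesis of Step 1 holds for all large $r$.} Let $r'$ maximize $M(s)s^{-5/4}$ over $s\geq r$. Step 1 applies to the radii $r'$ and gives $M(r'/2)\geq(\frac12-o(1))M(r')$ as $r\to\infty$. Since $2^{-5/4}<\frac12$, maximality forces $r'/2<r$. So $M(r')\le3M(r)$, and $M(tr)\le t^{5/4}M(r')\le3t^{5/4}M(r)$.

\emph{Step 3: a dichotomy.} Let $\vartheta(r)=M(2r)/M(r)-1\geq0$. In \eqref{eq:limit} we have $\vartheta(r_j)\to|a|$, and therefore
\[
\vartheta(r)\le1+o(1),\qquad\vartheta(2r)=\frac{2\vartheta(r)}{1+\vartheta(r)}+o(1).
\]
Suppose $0<\sigma<\limsup\vartheta$. For large $r$, $\vartheta(r)\geq\sigma$ implies $\vartheta(2r)\geq\sigma$. So $\ell=\liminf_k\vartheta(2^kr_0)$ is positive for some $r_0$, and $\ell=2\ell/(1+\ell)$ gives $\ell=1$. The convergence in \eqref{eq:limit} is locally uniform in $t$, by monotonicity, so $\vartheta(r)\to1$. We have shown that either $\vartheta\to1$ or $\vartheta\to0$.

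\emph{Step 4. If $\vartheta\to1$, then $u$ is wedge-like.} Now $|a|=1$ in \eqref{eq:limit}, so $v=|y|$ after a rotation. By Hartogs' lemma and $v_j\geq0$, it suffices to show that the $F_j$ accumulate only on $\{y=0\}$. Suppose that points $z_j\in F_j$ converge to the center of a disk $B\Subset\{y>0\}$. Then $\mu_j(B)\to0$, and the harmonic parts $h_j$ converge to $y$ smoothly inside $B$. Put
\[
\nu_j(s)=\mu_j(B\cap B_s(z_j)),\qquad s_j=\sup\{s:\nu_j(s)\geq s^{3/2}\}.
\]
Then $s_j>0$, because $z_j\in F_j$, and $s_j\to0$. Also $\nu_j(s_j)\geq s_j^{3/2}$, while $\nu_j(s)\le\min\{s^{3/2},\mu_j(B)\}$ for $s>s_j$. By dominated convergence,
\[
\int_B\frac{d\mu_j(\zeta)}{s_j+|\zeta-z_j|}\le\int_{s_j}^\infty\frac{\nu_j(s)}{s^2}\,ds\to0 .
\]
Take $\xi=\eta((z-z_j)/s_j)e_2$ in \eqref{eq:double}, where $\eta$ is smooth and $1_{B_1}\le\eta\le1_{B_2}$. The first term on the right is at least $s_j^{3/2}$. The kernel vanishes unless one of the points lies in $B_{2s_j}(z_j)$, and it is then bounded by $C/(s_j+|\zeta-z_j|)$, where $\zeta$ is the other point. So the double integral is $o(s_j^{3/2})$. But $\mathcal S(v_j,\xi)=O(s_j^{-1}\nu_j(4s_j)^2)=O(s_j^2)$ by \eqref{eq:statj} and \eqref{eq:area}. This is a contradiction.

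\emph{Step 5. If $\vartheta\to0$, then $u=L$.} Now $M(r)=O(r^{1/4})$, so $\Hm^1(F\cap B_r)=O(r^{1/4})$. All components of $Z$ are bounded, and $|Z\cap B_r|=O(r^{1/2})$.

We claim that no line missing $F$ has points of $F$ on both sides. Suppose that $\{x=x_0\}$ is such a line; it misses $Z$ as well. Apply \eqref{eq:double} to $u$ in $B=B_{4r}$, with $\xi=\eta(z/r)k(x)e_1$, where $k$ is smooth, $0\le k\le 1$, and $k=1_{\{x>x_0\}}$ near $Z\cap\overline B$. The mean of $|h+\frac{\mu(B)}{2\pi}\log r|$ over $B$ is $O(r^{1/4})$, so $|\nabla h|=O(r^{-3/4})$ in $B_{2r}$. Thus the first term in \eqref{eq:double} is $O(r^{-1/2})$, and so is $\mathcal S(u,\xi)$ by \eqref{eq:stat}. It follows that
\[
\iint_{B\times B}\eta(z/r)\,\frac{(k(\re z)-k(\re\zeta))\re(z-\zeta)}{|z-\zeta|^2}\,d\mu\,d\mu=O(r^{-1/2}).
\]
The integrand is nonnegative, and pairs separated by the line contribute an amount bounded below independently of $r$. This proves the claim.

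Let $p\in F$ with $|p|$ large. In Crofton's measure, the lines that cross the segment $[0,p]$ have measure $2|p|$. Those among them that meet $F$ have measure at most $C\int_F\min\{1,|p|/|\zeta|\}\,d\Hm^1\le C|p|^{1/4}$. So the claim forces $F$ to be bounded. For large $B$, the function $h$ is then independent of $B$ and entire with sublinear growth, hence constant. Taking $\xi=z$ near $Z$ in \eqref{eq:double} gives $\Hm^1(F)^2=4\pi|Z|$. Thus $Z$ is a disk, and $u$ is a constant plus the potential of its boundary. This is $L$, up to a similarity.
\end{proof}

\section{Symmetric solutions are explicit in dimension two}\label{sec:rigid}

By a \emph{Herglotz function} we mean here a meromorphic function $R$ on $\C$ that is real on $\R$ and maps the upper half-plane $\C_+$ into itself. Its zeros and poles are real, simple and interlacing. We list them together in increasing order as $t_k$, with $k$ in a finite or infinite interval of integers, and we put $I_k=(t_k,t_{k+1})$.

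\begin{lemma}\label{lem:herglotz}
Let $u$ be a wedge-like solution in $\R^2$ with $\Om$ connected, in the coordinates of Proposition \ref{prop:sym}. There are a conformal map $w\mapsto z$ from $\C_+$ onto $\Om^+=\Om\cap\{y>0\}$ and a Herglotz function $R$ such that, with $q=\sqrt R$ in the first quadrant,
\begin{equation}\label{eq:weier}
dz=\Big(1+\frac{q+q^{-1}}2\Big)dw,\qquad du=\re\Big(\frac{q^{-1}-q}2\,dw\Big),\qquad G:=u_x-iu_y=\frac{1-q}{1+q}.
\end{equation}
Moreover,
\begin{enumerate}[(a)]
\item $R(is)$ and $1/R(is)$ are $o(s)$ as $s\to+\infty$;
\item $\int_{I_k}(|R|^{1/2}-|R|^{-1/2})\,dt=0$ for every bounded interval $I_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Propositions \ref{prop:facts} and \ref{prop:sym}, each component of $Z$ is strictly convex, is symmetric in the $x$-axis and contains no vertical ray. So $\de\Om^+$ is the graph of a continuous function on $\R$. It consists of \emph{segments} of the axis inside $\Om$ and \emph{arcs} of $F$, which alternate and meet at a discrete set of corners.

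The holomorphic function $G$ maps $\Om^+$ into the lower half of the unit disk. It takes values in $(-1,1)$ on the segments and in the open lower semicircle on the arcs, and it equals $\pm1$ at the corners. So $q=(1-G)/(1+G)$ maps $\Om^+$ into the first quadrant, and $R=q^2$ is positive on the segments, negative on the arcs, and $0$ or $\infty$ at the corners.

Let $w=\frac12\int(1-G^2)\,dz$, with base point on $\de\Om^+$; this is one of the differentials in Traizet's representation \cite{Tra}. Along the arcs, $G\,dz$ is imaginary and $|G|=1$, so $G^2dz=-d\bar z$. Hence $dw$ is real along all of $\de\Om^+$. Since $\de_y\im w=\frac12\re(1-G^2)>0$, the harmonic function $\im w$ is positive in $\Om^+$ and vanishes on the boundary. Compose with a Riemann map from $\C_+$ onto the Jordan domain $\Om^+$ that fixes $\infty$. A positive harmonic function on $\C_+$ that vanishes on $\R$ is a multiple of the imaginary part, so the composition is affine. Thus $w$ maps $\Om^+$ conformally onto $\C_+$. As a function of $w$, $R$ extends by reflection to a Herglotz function, and \eqref{eq:weier} follows from the definitions.

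Condition (b) says that $u$ vanishes at both ends of a bounded segment, and that $y$ vanishes at both ends of a bounded arc. For (a), recall that $R(w)/w$ has a limit $\beta\geq0$ along rays in $\C_+$. If $\beta>0$, then $u=-\frac13\sqrt\beta\,\re w^{3/2}+o(|w|^{3/2})$, which is negative far out on the ray $\arg w=\pi/6$. If the corresponding limit $\beta$ for $-1/R$ is positive, then $u=\frac13\sqrt\beta\,\im w^{3/2}+o(|w|^{3/2})$, which is negative on the ray $\arg w=5\pi/6$.
\end{proof}

\begin{prop}\label{prop:rigid}
A Herglotz function with properties (a) and (b) satisfies $\rho R'=R^2-2cR+1$ for some constants $\rho>0$ and $c\in[-1,1]$.
\end{prop}

\begin{proof}
Let $-\rho_k<0$ be the residue at $t_k$ of whichever of $R$ and $-1/R$ has a pole there, and let $E=\{t\in\R:R(t)<0\}$. By (a), the additive and exponential representations of Herglotz functions (see \cite{AD}) give
\begin{equation}\label{eq:reps}
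R'=\sum_{\rm poles}\frac{\rho_j}{(t_j-w)^2},\qquad\Big(-\frac1R\Big)'=\sum_{\rm zeros}\frac{\rho_j}{(t_j-w)^2},\qquad\frac{R'}R=\int_E\frac{dt}{(t-w)^2}.
\end{equation}
We will show that $\rho_k$ does not depend on $k$. The hypotheses are invariant under $R\mapsto-1/R$ and under $R(w)\mapsto1/R(-w)$. So when we study a bounded interval $I_k$, we may assume that $R>0$ on it. Then $R$ increases from $0$ to $\infty$ on $I_k$.

\emph{Step 1: $\rho_k,\rho_{k+1}\le|I_k|$.} On $I_k$ write $R=\frac{w-t_k}{t_{k+1}-w}e^{\psi}$. By \eqref{eq:reps}, $\psi'=-\int_{\R\setminus(E\cup I_k)}(t-w)^{-2}dt\le0$. The first factor satisfies (b) by itself, so $\psi$ vanishes somewhere in $I_k$. Hence $\rho_k=|I_k|e^{-\psi(t_k)}$ and $\rho_{k+1}=|I_k|e^{\psi(t_{k+1})}$ are at most $|I_k|$.

Let $\varrho$ be the piecewise affine function with $\varrho(t_j)=\rho_j$, extended as a constant beyond a first or last $t_j$. By Step 1, its Lipschitz constant $K$ is at most $1$. We now fix a bounded $I_k$ and estimate the slope $\sigma$ of $\varrho$ on it.

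\emph{Step 2: two linear relations.} Let $w(\phi)$ be the inverse of $\phi=\log R$ on $I_k$. Condition (b) reads
\[
\int_0^\infty\sinh(\phi/2)\,\big(w'(\phi)-w'(-\phi)\big)\,d\phi=0 .
\]
So $w'(\phi)=w'(-\phi)$ for some $\phi>0$. After a translation, the two corresponding points are $\pm r$, and $I_k=(-a,b)$ with $a,b>r>0$. Thus
\[
R(r)R(-r)=1,\qquad\int_E\frac{dt}{(t-r)^2}=\int_E\frac{dt}{(t+r)^2}=:p>0 .
\]
Put $A(t)=1/(t^2-r^2)$. By the first equality, $R$ and $-1/R$ have the same increment from $-r$ to $r$. By \eqref{eq:reps}, this means $\sum_{\rm poles}\rho_jA(t_j)=\sum_{\rm zeros}\rho_jA(t_j)$. The poles are the left endpoints of the components of $E$, and the zeros are the right endpoints. Our two equalities therefore become
\begin{equation}\label{eq:linear}
\int_E(\varrho A)'\,dt=0,\qquad\int_EA'\,dt=0 .
\end{equation}
Note also that $\int_EA\le p$, by the Cauchy--Schwarz inequality.

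\emph{Step 3: a bound on distant intervals.} For $t\notin I_k$, let $g(t)$ be the measure of the part of $\R\setminus E$ that lies between $I_k$ and $t$. We claim that
\begin{equation}\label{eq:key}
2\int_Eg\,|A'|\,dt\le\frac{79}{80}\,p .
\end{equation}
Suppose that the component $J$ of $E$ starting at $b$ is bounded. On $I_k$, the function $\psi_1(w)=\log R(w)-\int_J\frac{dt}{t-w}$ has derivative $\int_{E\setminus J}(t-w)^{-2}dt$. Also $\psi_1(b)=\log(\rho_{k+1}/|J|)\le0$, by Step 1 applied to $J$. Hence
\[
\log R(w)\le\int_J\frac{dt}{t-w}+\int_{E\setminus J}\Big(\frac1{t-w}-\frac1{t-b}\Big)dt .
\]
Adding these inequalities at $w=\pm r$, we obtain
\begin{equation}\label{eq:neighbor}
\int_{E\setminus J}\Big(\frac1{t-b}-\frac t{t^2-r^2}\Big)dt\le\int_J\frac{t\,dt}{t^2-r^2}.
\end{equation}

Substitute $\tau=\operatorname{sgn}(t)\sqrt{t^2-r^2}$, and mark the resulting objects with a hat. Then $A=\tau^{-2}$, $t\,dt/(t^2-r^2)=d\tau/\tau$ and $d\tau/dt\geq1$. In particular $dt/(|t|+b)\le d\tau/(|\tau|+\hat b)$. This implies $dt/(t-b)\geq d\tau/(\tau-\hat b)$, directly for $t<0$, and for $t>b$ because $t^2-b^2=\tau^2-\hat b^2$. So \eqref{eq:neighbor} gives
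\[
\int_{\hat E\setminus\hat J}\frac{\hat b\,d\tau}{\tau(\tau-\hat b)}\le\int_{\hat J}\frac{d\tau}\tau .
\]
The mirror inequality holds for the component of $E$ ending at $-a$, if it is bounded, and $\int_{\hat E}\tau^{-3}d\tau=0$ by \eqref{eq:linear}. Thus $\hat E$ satisfies the hypotheses of Proposition \ref{prop:app}. Since $g(t)\le\hat g(\tau)$, we have
\[
2\int_Eg|A'|\,dt\le4\int_{\hat E}\frac{\hat g\,d\tau}{|\tau|^3},\qquad p=\int_E\frac{t^2+r^2}{(t^2-r^2)^2}\,dt\geq\int_{\hat E}\frac{d\tau}{\tau^2},
\]
and \eqref{eq:key} follows.

\emph{Step 4: a contraction.} The relations \eqref{eq:linear} also hold for $-\varrho$, so we may assume that $\sigma\geq0$. Let $l$ be the affine function that agrees with $\varrho$ on $I_k$, and let $d=l-\varrho$. Since $((t+r)A)'=-(t-r)^{-2}$, \eqref{eq:linear} gives $\int_E(dA)'=-\sigma p$. The function $d$ vanishes on $I_k$, so Fubini's theorem yields
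\[
\sigma p=\int_{\R\setminus I_k}d'(t)\,\Sigma(t)\,dt,\qquad\Sigma(t)=\int_{E_t}|A'|-1_E(t)A(t).
\]
Here $E_t=E\cap(t,\infty)$ for $t\geq b$, and $E_t=E\cap(-\infty,t)$ for $t\le-a$. On $E$ we have $-A\le\Sigma\le0$. Off $E$ we have $\Sigma\geq0$, and the integral of $\Sigma$ over $\R\setminus(E\cup I_k)$ equals $\int_Eg|A'|$. Since $\sigma-K\le d'\le2K$,
\[
\sigma p\le(K-\sigma)\int_EA+2K\int_Eg|A'|\le(K-\sigma)p+\frac{79}{80}Kp .
\]
So $|\sigma|\le\frac{159}{160}K$ on every bounded $I_k$. As $K$ is finite, $K=0$.

\emph{Step 5.} All $\rho_j$ equal a single number $\rho$. By \eqref{eq:reps}, $(R+1/R)'=\rho\,(R'/R)'$, which integrates to the stated equation with $c\in\R$. If $|c|>1$, then $R$ is a M\"obius function of $e^{\lambda w}$ with $\lambda$ real. It has an imaginary period, so it takes real values in $\C_+$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
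Let $\Om$ be connected, and suppose that $u$ is neither $P$ nor $L$. By Proposition \ref{prop:dich}, $u$ is wedge-like, so Lemma \ref{lem:herglotz} and Proposition \ref{prop:rigid} apply. An increasing affine change of $w$ corresponds in \eqref{eq:weier} to a similarity. After such a change, the differential equation gives
\begin{equation}\label{eq:list}
R=\frac{w-1}{w+1}\quad(c=1),\qquad R=\frac{1+w}{1-w}\quad(c=-1),\qquad R=\frac{\tan w-\tan a}{\tan w+\tan a}\quad(c=\cos2a),
\end{equation}
where $0<a<\pi/2$. In the first case $z=w+\sqrt{w^2-1}$ and $u=\log|z|$. In the second, $z=w+\arcsin w$ and $u=\re\sqrt{1-w^2}$, so $u=H$. In the third,
\[
dz=\Big(1+\frac{\cos a\,\sin w}{\sqrt{\sin^2w-\sin^2a}}\Big)dw,\qquad du=\re\frac{\sin a\,\cos w\;dw}{\sqrt{\sin^2w-\sin^2a}} .
\]
This solution has period $\pi(1+\cos a)$, with one oval in each period, and $u_y\to\tan(a/2)$ as $y\to+\infty$. In particular there is at most one periodic solution, up to similarity, with a given slope $\alpha=\tan(a/2)\in(0,1)$. It is the solution $S_\alpha$ of \cite{BSS} (see also \cite{Tra}).

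If $\Om$ is disconnected, the restriction of $u$ to each component, extended by zero, is on the list just obtained. The positive phases of $L$, $H$ and $S_\alpha$ have density one at infinity and leave no room for another component. So $\Om$ consists of two half-planes with disjoint closures.
\end{proof}

\section{Growth of the Morse index}\label{sec:index}

As in \cite[Section 5]{BK}, we use the map $G$ to transplant $Q$ to the unit disk.

\begin{prop}\label{prop:index}
If $u=S_\alpha$ has least period $T$, then $\ind(u,B_r)/r\to4/T$.
\end{prop}

\begin{proof}
By \eqref{eq:list}, $|R|=1$ on the lines $\re w\in\frac\pi2\mathbb Z$, and $R$ maps each half-strip between them conformally onto the part of $\C_+$ inside or outside the unit circle. By \eqref{eq:weier}, these lines correspond to vertical lines with spacing $T/2$. They cut $\Om$ into cells, and $G$ maps each cell conformally onto a half-disk $D=\{|G|<1,\ \pm\re G>0\}$. Along $F$ we have $\mathrm{H}_F\,d\Hm^1=|dG|$, because $\overline G$ is a unit normal. So the contribution of a cell to $Q(\phi,\phi)$ is
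\[
Q_0(\psi)=\int_D|\nabla\psi|^2-\int_{\de D\cap\{|G|=1\}}\psi^2\,d\Hm^1,\qquad\psi=\phi\circ G^{-1}.
\]
The Steklov eigenvalues of the disk are $0,1,1,2,2,\dots$. By even reflection, $Q_0(\psi)\geq0$ whenever $\psi$ has mean zero on the semicircle. Hence $\ind(u,B_r)$ is at most the number of cells that meet $B_r$, which is at most $4r/T+2$.

For the lower bound, take an even number $N$ of consecutive cells, and let $\phi_i$ equal $|u_x|$ on the $i$-th cell and zero elsewhere. Since $Q_0(\re G)=0$, we have $Q(\phi_i,\phi_j)=0$ for all $i,j$. For $i<N$, let $\psi_i\geq0$ be a bump function on a small disk in $\Om$ centered on the wall between cells $i$ and $i+1$. By the Hopf lemma, $Q(\phi_j,\psi_i)<0$ for $j\in\{i,i+1\}$, and it vanishes for all other $j$. So the matrix $(Q(\phi_j,\psi_i))_{i,j<N}$ is triangular and invertible. On the span of $\{\phi_i,\psi_i\}_{i<N}$, the form $Q$ is therefore nondegenerate and vanishes on a subspace of half the dimension. Its index there is $N-1$.

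Since $u_x\to0$ as $|y|\to\infty$, we can replace $\phi_i$ by $(\phi_i-\e)^+$ and then smooth. This gives an $(N-1)$-dimensional space of test functions, compactly supported in the block of $N$ cells, on which $Q$ is negative definite. Translating the block, we get $\liminf\ind(u,B_r)/r\geq\frac{N-1}N\cdot\frac4T$. Now let $N\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:index}]
Combine Theorem \ref{thm:main} and Proposition \ref{prop:index} with the values $\ind(P)=0$ and $\ind(L)=\ind(H)=1$ from \cite[Theorem 1.1]{BK}.
\end{proof}

\appendix

\section{An integral inequality}

\begin{prop}\label{prop:app}
Let $a,b>0$ and $z_\pm\in(0,\infty]$. Let $E\subset\R\setminus(-a,b)$ be a measurable set that contains $J_+=(b,(1+z_+)b)$ and $J_-=(-(1+z_-)a,-a)$. Assume that
\[
\int_E\frac{dt}{t^3}=0,\qquad\int_{E\setminus J_+}\frac{b\,dt}{t(t-b)}\le\log(1+z_+),\qquad\int_{E\setminus J_-}\frac{a\,dt}{t(t+a)}\le\log(1+z_-).
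\]
Let $g(t)$ be the measure of the part of $\R\setminus E$ between $(-a,b)$ and $t$. Then
\[
\mathcal D:=\int_E\frac{|t|-4g(t)}{|t|^3}\,dt\geq\frac1{80}\int_E\frac{dt}{t^2}.
\]
\end{prop}

\begin{proof}
\emph{Case 1: $z_+,z_-\geq2/7$.} For $t>b$ we have $1_E=1-g'$, and integration by parts gives
\[
\int_{E\cap(b,\infty)}\frac{t-4g}{t^3}\,dt=\frac1b-6\int_b^\infty\frac{g(t-g)}{t^4}\,dt .
\]
With $\beta=9b/7$ we have $0\le g\le(t-\beta)^+$. So $g(t-g)$ vanishes for $t\le\beta$, is at most $\beta(t-\beta)$ on $[\beta,2\beta]$, and is at most $t^2/4$ beyond. The right side is therefore at least
\[
\frac1b-\frac1{2\beta}-\frac3{4\beta}=\frac1{36b}\geq\frac1{36}\int_{E\cap(b,\infty)}\frac{dt}{t^2}.
\]
The same holds on the left.

\emph{Case 2: $\min(z_+,z_-)<2/7$.} By reflection and scaling, assume that $z:=z_+\le z_-$ and $a+b=1$. Put
\[
J=(-(1+z)a,-a),\qquad E'=E\setminus(J_+\cup J),\qquad N=\int_{J_+}\frac{dt}{t^2}=\frac z{b(1+z)} .
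\]
On $E$ we have
\begin{equation}\label{eq:tangent}
\frac1{t(t-b)}\geq\frac1{t^2}+\frac b{t^3},
\end{equation}
the difference being $b^2/(t^3(t-b))$. By the first two hypotheses,
\begin{equation}\label{eq:pN}
\int_E\frac{dt}{t^2}=\int_E\Big(\frac1{t^2}+\frac b{t^3}\Big)dt\le2N+\frac{\log(1+z)}b\le4N .
\end{equation}

Since $g\le t-b$ on the right and $g\le|t|-a$ on the left, \eqref{eq:tangent} also gives
\[
\frac{4g-|t|}{|t|^3}\le\frac3{t(t-b)}+\frac{4(a-b)}{t^3}\quad\text{on }E'.
\]
We compute
\[
\int_J\frac{b\,dt}{t(t-b)}=\log\frac{1+z}{1+az},\qquad\int_{J_+\cup J}\frac{dt}{t^2}=\frac Na,\qquad\int_{J_+\cup J}\frac{dt}{t^3}=\frac{2+z}{2(1+z)}\cdot\frac{a-b}{a^2b}\,N .
\]
As $g=0$ on $J_+\cup J$, the first two hypotheses now yield
\[
\frac{\mathcal D}N\geq\frac1a-\frac{3(1+z)}z\log(1+az)+\frac{2(2+z)}{1+z}\cdot\frac{(a-b)^2}{a^2b}.
\]
The right side decreases in $z$, because $\frac{1+z}z\log(1+az)=\int_0^a\frac{1+z}{1+sz}\,ds$. So we may set $z=2/7$. Write $a=\frac12+\delta$, and use
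\[
\frac1a\geq2-4\delta,\qquad\log\Big(1+\frac{2a}7\Big)\le\log\frac87+\frac\delta4,\qquad a^2b\le\frac4{27}.
\]
We obtain
\[
\frac{\mathcal D}N\geq2-\frac{27}2\log\frac87-\frac{59}8\delta+96\delta^2\geq2-1.803-0.142>\frac1{20}.
\]
Together with \eqref{eq:pN}, this proves the proposition.
\end{proof}

\end{document}
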